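\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem*{Theorem}{Theorem}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{subsection}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\IDB}{I\underline{\Omega}}
\newcommand{\bR}{\mathbf R}
\newcommand{\lotimes}{\otimes^{\mathbf L}}
\newcommand{\lra}{\longrightarrow}
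\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\hh}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\IC}{IC}

\begin{document}
\title{Regular rings and perfect Du Bois complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of Kunz's theorem in characteristic zero. Given any proper surjection $f\colon Z\to X$ from a smooth variety, $X$ is smooth exactly when the complexes $\bR f_*\Omega^p_Z$ are perfect. Likewise, a complex variety is smooth exactly when its Du Bois complexes are perfect. Both results follow from a finer statement: for $m\ge1$, the Du Bois complexes, respectively the intersection Du Bois complexes, of degree at most $m$ are perfect if and only if the variety is a local complete intersection with $m$-Du Bois, respectively $m$-rational, singularities.
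\end{abstract}

\maketitle

\section{Introduction}
This paper is about detecting regularity in characteristic zero by homological means. In positive characteristic this is done by the Frobenius map, which is flat precisely for regular rings, by a theorem of Kunz~\cite{Kunz}. Bhatt, Iyengar, and Ma~\cite[Theorem~4.7]{BIM} carried this over to noetherian rings with $p$ in the Jacobson radical. Such a ring is regular as soon as it has a perfectoid algebra of finite flat dimension that is surjective on spectra, and it does not matter which perfectoid algebra is used.

A variety in characteristic zero has no Frobenius map, but it has smooth proper covers. We prove that the Hodge cohomology of any one of them detects regularity. Recall that a complex is \emph{perfect} if it is locally quasi-isomorphic to a bounded complex of finite free modules.

\begin{Theorem}[see Theorem~\ref{thm:kunz}]
Let $X$ be a separated scheme of finite type over a field of characteristic zero, and let $f\colon Z\to X$ be a proper surjective map with $Z$ smooth. Then $X$ is smooth if and only if $\bR f_*\Omega^p_Z$ is perfect for each $p\le\lceil(\dim X)/2\rceil$.
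\end{Theorem}

The closest earlier result is due to Ma and Schwede~\cite{MS}: a local domain essentially of finite type over a field is regular if and only if $\bR f_*\cO_Z$ is perfect for \emph{every} regular alteration $f$. See also~\cite{Lank} for a criterion in terms of blowups. The structure sheaf of an arbitrary single cover cannot suffice, since $\bR f_*\cO_Z\simeq\cO_X$ for a resolution of a rational singularity. The theorem says that differential forms supply the missing information. It applies to every resolution of singularities, including small ones.

There is also a version that involves no choice of cover. It uses the Du Bois complexes $\DB^p_X$ of~\cite{DB} and their analogues $\IDB^p_X$ for intersection cohomology. The former are natural substitutes for perfectoid algebras: over a $p$-adic field they are the graded pieces of the cohomology of the structure sheaf computed on perfectoid covers, as Guo~\cite{Guo} has shown. We determine when they are perfect.

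\begin{Theorem}[see Theorem~\ref{thm:main} and Corollary~\ref{cor:smooth}]
Let $X$ be a complex variety and $m\ge1$.
\begin{enumerate}[\quad\rm(1)]
\item The complexes $\DB^0_X,\dots,\DB^m_X$ are perfect if and only if $X$ is a local complete intersection with $m$-Du Bois singularities.
\item The complexes $\IDB^0_X,\dots,\IDB^m_X$ are perfect if and only if $X$ is a local complete intersection with $m$-rational singularities.
\end{enumerate}
In particular, $X$ is smooth if and only if $\DB^p_X$ is perfect for each $p\le\lceil(\dim X)/2\rceil$.
\end{Theorem}

The bound on $p$ in the last assertion is optimal in every positive dimension (Example~\ref{ex:quadric}). The ``if'' parts of (1) and (2) follow quickly from work of Musta\c t\u a and Popa~\cite{MP} and of Chen, Dirks, and Musta\c t\u a~\cite{CDM}. The content lies in the converses, which rest on two results in local algebra.

The first (Theorem~\ref{thm:ci}) says that a local ring is a complete intersection if differentiation along a smooth cover factors through a perfect complex. The proof exhausts the homotopy Lie algebra by finite dimensional ideals. The idea that maps to objects of finite projective dimension produce elements of the radical of this Lie algebra comes from Briggs~\cite{Briggs} and Briggs and Iyengar~\cite{BI}, who build on Avramov and Halperin~\cite{AH}. The Euler derivation was used to a related end, for graded rings, by Avramov and Herzog~\cite{AHe}.

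The second (Theorem~\ref{thm:jacobian}) says that over a complete intersection the Jacobian ideal annihilates no nonzero module of finite length and finite projective dimension. It is applied to the first nonzero quotient of the order filtration on local cohomology by the Hodge filtration, which the Jacobian ideal does annihilate.

Perfectoid algebras also detect finite projective dimension of arbitrary finitely generated modules~\cite[Theorem~4.1]{BIM}. For Du Bois complexes we obtain this only over hypersurfaces; see Remark~\ref{rem:test}.

\section{A criterion for complete intersections}
In this section $k$ is a field of characteristic zero and $(R,\fm)$ is a noetherian local $k$-algebra with residue field $k$. Complexes are graded cohomologically, and $\hh_n$ stands for $\hh^{-n}$. Let $T$ be a finite product of power series rings over $k$, each in finitely many variables. Write $\fn$ for its Jacobson radical and $d\colon T\to\Omega_T$ for its universal continuous derivation.

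\begin{theorem}
\label{thm:ci}
Let $\rho\colon R\to T$ be a map of $k$-algebras with $\rho(\fm)\subseteq\fn$, such that the induced map $\widehat R\to T$ is injective. Suppose there exist
\begin{enumerate}[\quad\rm(a)]
\item a perfect $R$-complex $P$ with $\hh^i(P)=0$ for $i<0$,
\item a $k$-linear derivation $\delta\colon R\to\hh^0(P)$, and
\item a morphism $\theta\colon P\to\Omega_T$ in the derived category of $R$ with $\hh^0(\theta)\circ\delta=d\circ\rho$.
\end{enumerate}
Then $R$ is a complete intersection.
\end{theorem}

The proof is given after some preparation.

\subsection{The homotopy Lie algebra}
\label{ss:lie}
Let $\pi(R)$ be the graded Lie algebra of primitive elements in the Hopf algebra $\Ext_R(k,k)$; see~\cite[\S10]{Av98}. It is concentrated in positive degrees, and its components are finite dimensional. We use the following results.
\begin{enumerate}[\quad\rm(1)]
\item The sum of all solvable ideals of $\pi(R)$ is finite dimensional~\cite[Theorems B and C]{FHJLT}.
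\item If $\pi(R)$ is finite dimensional, then $R$ is a complete intersection. This is due to Gulliksen; see~\cite[Theorem~7.3.3]{Av98}.
\item The map $\Tor^R(k,k)\to\Tor^{R/\fm^j}(k,k)$ is injective for $j\gg0$. This is due to Levin; see~\cite[Theorem~4.1]{Av78}.
\end{enumerate}

\subsection{Bar constructions}
\label{ss:bar}
Let $\fa$ be a graded-commutative dg $k$-algebra without unit. Its bar construction
\[
B(\fa)=\bigoplus_{r\ge0}(\fa[1])^{\otimes r}
\]
is a commutative dg Hopf algebra under the shuffle product and deconcatenation. We call its elementary tensors \emph{words} and their factors \emph{letters}. The complex $Q(\fa)$ of indecomposables of $B(\fa)$ is a dg Lie coalgebra.

As $k$ has characteristic zero, the first Eulerian idempotent gives a natural chain map $Q(\fa)\to B(\fa)$ splitting the projection. On words of length $r$ it is given by an element of the group algebra of the symmetric group on $r$ letters. It extends to an isomorphism of dg algebras $\Sym Q(\fa)\cong B(\fa)$; see~\cite[\S4.5 and Appendix~A]{Loday}. Consequently
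\begin{equation}
\label{eq:sym}
\hh(B(\fa))\cong\Sym\hh(Q(\fa))\,.
\end{equation}
For $\fa=\fm$ the left side is the Hopf algebra $\Tor^R(k,k)$. Hence the graded $k$-dual of $\hh(Q(\fm))$ is the Lie algebra $\pi(R)$.

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
Represent $\theta$ by chain maps $P\xleftarrow{\simeq}P'\to\Omega_T$, and replace $P$ by the soft truncation $\tau_{\ge0}P'$. We may thus assume that $P^i=0$ for $i<0$ and that $\theta$ is a chain map. Then $\hh^0(P)\subseteq P^0$, and we can form the complexes
\[
\fa=\bigl(\fm\xrightarrow{\ \delta\ }P^0\lra P^1\lra\cdots\bigr)
\qquad\text{and}\qquad
\fb=\bigl(\fm\xrightarrow{\ d\rho\ }\Omega_T\bigr),
\]
with $\fm$ in degree zero. Each is a graded-commutative dg algebra: $\fm$ acts in the given way, and products of elements of positive degree are zero. The map $\theta$ yields morphisms of dg algebras $\fa\to\fb\to\fm$ that are the identity in degree zero.

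Define the \emph{weight} of a word in $B(\fa)$ or $B(\fb)$ to be the number of its letters that lie in the part of positive degree. The product, the coproduct, and the Eulerian idempotent preserve weight. So does the differential, except for the terms coming from $\delta$ or $d\rho$, which raise it by one. Let $F^w$ denote the subcomplex spanned by the words of weight at least $w$. Set $Q=Q(\fa)$, with the induced filtration. Then $Q/F^1Q=Q(\fm)$.

\begin{claim}
\label{cl:finite}
For each $w\ge1$ the total homology of $F^wQ/F^{w+1}Q$ is finite dimensional.
\end{claim}

Let $\fa_0$ be the dg algebra obtained from $\fa$ by replacing $\delta$ with $0$. Then $B(\fa_0)$ and $Q(\fa_0)$ are graded by weight as complexes, and $F^wQ/F^{w+1}Q=Q(\fa_0)_w$. The complex $B(\fa_0)_w$ is the iterated two-sided bar construction
\[
B(\fm)\otimes_kP\otimes_kB(\fm)\otimes_k\cdots\otimes_kP\otimes_kB(\fm)
\]
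with $w$ copies of $P$. It computes $k\lotimes_RP\lotimes_R\cdots\lotimes_RP\lotimes_Rk$. Since $P$ is perfect, the $R$-complex $k\lotimes_RP$ is quasi-isomorphic to a finite direct sum of shifts of $k$. Applying this $w$ times gives
\[
\hh(B(\fa_0)_w)\cong W_w\otimes_k\Tor^R(k,k)
\]
for a finite dimensional graded vector space $W_w$. On the other hand, \eqref{eq:sym} gives
\[
\hh(B(\fa_0)_w)\cong W'_w\otimes_k\Tor^R(k,k)\,,
\]
where $W'_w$ is the part of weight $w$ in $\Sym\hh(Q(\fa_0)_{>0})$. These spaces are bounded below in homological degree and finite dimensional in each degree. We may therefore cancel the Poincar\'e series of $\Tor^R(k,k)$ and conclude that $W'_w$ is finite dimensional. It contains $\hh(Q(\fa_0)_w)$, so the claim holds.

\begin{claim}
\label{cl:zero}
Fix $n\ge1$. For $N\gg0$ the map $\hh_n(Q/F^NQ)\to\hh_n(Q(\fm))$ is zero.
\end{claim}

The splitting in \ref{ss:bar} is natural and respects $F$, and $\fa\to\fm$ factors through $\fb$. It thus suffices to prove that
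\begin{equation}
\label{eq:zero}
\hh_n(B(\fb)/F^N)\lra\hh_n(B(\fm))
\end{equation}
is zero for $N\gg0$. We use a second filtration, by order of vanishing. For $j\ge1$ set
\[
\fm_j=\rho^{-1}(\fn^j)\qquad\text{and}\qquad V^j\fb=\bigl(\fm_j\lra\fn^{j-1}\Omega_T\bigr).
\]
These are subcomplexes with $V^1\fb=\fb$ and $V^i\fb\cdot V^j\fb\subseteq V^{i+j}\fb$. Let $V^NB(\fb)$ be the sum of the subspaces $V^{j_1}\fb\otimes\cdots\otimes V^{j_r}\fb$ with $\sum j_i\ge N$. It is a subcomplex. Define $V^NB(\fm)$ in the same way from the ideals $\fm_j$.

The differential of $\gr^j_V\fb$ is the composition
\[
\fm_j/\fm_{j+1}\hookrightarrow\fn^j/\fn^{j+1}\xrightarrow{\ d\ }\fn^{j-1}\Omega_T/\fn^j\Omega_T\,.
\]
It is injective, by Euler's formula. Thus the cohomology of $(\gr_V\fb)[1]$ is concentrated in degree zero, and the same is true of its tensor powers. The complex $\gr^j_VB(\fb)$ has a finite filtration, by length of words, whose subquotients are direct summands of such tensor powers. It follows that
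\[
\hh_n(B(\fb)/V^N)=0\qquad\text{for all $N\ge1$.}
\]
A word of weight at least $N$ has at least $N$ letters, so $F^NB(\fb)\subseteq V^NB(\fb)$. Hence the composition of \eqref{eq:zero} with the map
\begin{equation}
\label{eq:inj}
\hh_n(B(\fm))\lra\hh_n(B(\fm)/V^N)
\end{equation}
factors through $\hh_n(B(\fb)/V^N)$, and so is zero.

It remains to see that \eqref{eq:inj} is injective for $N\gg0$. Choose $j$ as in \ref{ss:lie}(3). Since $\widehat R\to T$ is injective, Chevalley's lemma gives an integer $l$ with $\fm_l\subseteq\fm^j$. Let $N\ge(n+1)l$. Each of the words spanning $V^NB(\fm)$ that has length at most $n+1$ has a letter in $\fm_l$. Therefore, in homological degrees at most $n+1$, the map $B(\fm)\to B(\fm/\fm^j)$ factors through $B(\fm)/V^N$. This map is injective on $\hh_n$ by the choice of $j$, so \eqref{eq:inj} is injective as well. The claim is proved.

\medskip

Now let $\fg_w$ be the graded $k$-dual of $Q/F^{w+1}Q$. These form an ascending chain of subcomplexes of the dg Lie algebra dual to $Q$. As the cobracket preserves weight, one has $[\fg_0,\fg_w]\subseteq\fg_w$. Thus $\fg_0\subseteq\fg_w$ is an inclusion of dg modules over the dg Lie algebra $\fg_0$, and
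\[
\fk_w=\ker\bigl(\pi(R)=\hh(\fg_0)\lra\hh(\fg_w)\bigr)
\]
is an ideal of $\pi(R)$. It is the image of the connecting map from $\hh(\fg_w/\fg_0)$, so it is finite dimensional by Claim~\ref{cl:finite}. Being positively graded, it is then solvable. By Claim~\ref{cl:zero}, each component $\pi^n(R)$ lies in $\fk_w$ for $w\gg0$. Hence $\pi(R)$ is a sum of solvable ideals, and \ref{ss:lie}(1) and (2) show that $R$ is a complete intersection.
\end{proof}

\section{Jacobian ideals and finite projective dimension}
Let $k$ be a field of characteristic zero and set $S=k[[x_1,\dots,x_n]]$. Write $\fn$ for its maximal ideal and $\Omega^i$ for its modules of continuous differential forms.

\begin{theorem}
\label{thm:jacobian}
Let $f_1,\dots,f_c\in\fn$ be a regular sequence, $R=S/(f_1,\dots,f_c)$, and $J$ the ideal generated by the $c\times c$ minors of $(\partial f_i/\partial x_l)$. If $M$ is a nonzero $R$-module of finite length and finite projective dimension, then $JM\ne0$.
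\end{theorem}

When $\dim R=0$ this amounts to the nonvanishing of the Jacobian determinant, a result of Scheja and Storch~\cite{SS}. The proof in general uses the following classical computation; see~\cite{ALJ}.

\subsection{The top Atiyah class}
\label{ss:atiyah}
Let $M$ be an $S$-module of finite length and $G$ a finite free resolution of $M$. Choose bases, let $D_i$ be the matrix of $G_i\to G_{i-1}$, and let $dD_i$ be the matrix of one-forms obtained by differentiating its entries. Up to sign, the $dD_i$ represent the Atiyah class of $M$. The $n$th power of that class is, up to sign, the element $a(M)\in\Ext^n_S(M,M\otimes_S\Omega^n)$ represented by
\begin{equation}
\label{eq:atiyah}
G_n\xrightarrow{\ dD_1\wedge\cdots\wedge dD_n\ }G_0\otimes_S\Omega^n\lra M\otimes_S\Omega^n\,.
\end{equation}
It does not depend on the choices, and \emph{$a(M)\ne0$ when $M\ne0$.}

We recall the reason. The complex $\Hom_S(G,G)$ has homology of finite length, so the trace induces a map
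\[
\tau\colon\Ext^n_S(M,M\otimes_S\Omega^n)\cong\hh^n_{\fn}(\Hom_S(G,G)\otimes_S\Omega^n)\lra\hh^n_{\fn}(\Omega^n)\,.
\]
An extension of two modules has a resolution with block triangular differentials. Its block triangular endomorphisms again form a complex with homology of finite length, and their trace is the sum of the traces of the diagonal blocks. So $\tau(a(M))$ is additive on short exact sequences. Computing with the Koszul resolution of $k$ then gives
\[
\tau(a(M))=\pm\,n!\,\operatorname{length}(M)\left[\frac{dx_1\wedge\cdots\wedge dx_n}{x_1\cdots x_n}\right].
\]

\begin{proof}[Proof of Theorem~\ref{thm:jacobian}]
Let $K=S\otimes_k\Lambda(e_1,\dots,e_c)$ be the Koszul complex on $f_1,\dots,f_c$. It is a dg algebra quasi-isomorphic to $R$. Let $G=K\otimes_kU$ be a minimal semifree resolution of $M$ as a dg $K$-module. Then
\[
U_i\cong\Tor^K_i(k,M)\cong\Tor_i^R(k,M)\,.
\]
Since $M$ has finite projective dimension over $R$, the space $U$ is finite dimensional and lies in homological degrees $0,\dots,n-c$. Therefore $G$ is a finite free resolution of $M$ over $S$, with
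\[
G_0=S\otimes_k\Lambda^0\otimes_kU_0\qquad\text{and}\qquad G_n=S\otimes_k\Lambda^c\otimes_kU_{n-c}\,.
\]
Use the basis of $G$ given by the monomials in the $e_i$ and a basis of $U$. By the Leibniz rule the differential of $G$ has the form
\[
D=\sum_{i=1}^cf_i\,\iota_i+D'\,.
\]
Here $\iota_i$ is the contraction that removes $e_i$, so it is a constant matrix lowering the exterior degree by one, while $D'$ does not lower the exterior degree. Thus $dD=\sum_idf_i\,\iota_i+dD'$.

Expand the product $dD_1\wedge\cdots\wedge dD_n$ accordingly. It takes exterior degree $c$ to exterior degree $0$, so each nonzero term has at least $c$ factors of the form $df_i\,\iota_i$. As $df_i\wedge df_i=0$, the entries of such a term are multiples of $df_1\wedge\cdots\wedge df_c$. Hence they lie in $J\Omega^n$. If $JM=0$, then the map \eqref{eq:atiyah} is zero, which contradicts \ref{ss:atiyah}.
\end{proof}

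\begin{corollary}
\label{cor:jacobian}
Let $Y$ be a smooth affine complex variety, $X\subseteq Y$ the subscheme defined by a regular sequence $f_1,\dots,f_c$, and $J\subseteq\cO_X$ its Jacobian ideal. A coherent $\cO_X$-module that is perfect and annihilated by $J$ is zero.
\end{corollary}

\begin{proof}
Suppose $M$ is a nonzero such module, and let $\xi$ be a generic point of its support. Write $\widehat\cO_{Y,\xi}=k[[y_1,\dots,y_r]]$, with a coefficient field $k$ containing $\bbC$. Each $\partial/\partial y_l$ is a $\bbC$-linear derivation. By the chain rule, the $c\times c$ minors of $(\partial f_i/\partial y_l)$ therefore lie in $J\widehat\cO_{X,\xi}$. They annihilate $M_\xi$, which is nonzero, of finite length, and of finite projective dimension over $\widehat\cO_{X,\xi}$. This contradicts Theorem~\ref{thm:jacobian}.
\end{proof}

\section{Recollections on Du Bois complexes}
A \emph{complex variety} is a reduced separated scheme of finite type over $\bbC$. It may be reducible. This section collects what we need from the theory of mixed Hodge modules.

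\subsection{Graded de Rham complexes}
\label{ss:dr}
For a complex variety $X$, possibly singular, Saito's theory provides exact functors $\gr^F_p\DR$ from the bounded derived category of mixed Hodge modules on $X$ to $D^b_{\mathrm{coh}}(X)$. They commute with restriction to open subsets and with proper direct images. Grothendieck duality on $X$ takes $\gr^F_p\DR(\mathcal K)$ to $\gr^F_{-p}\DR(\mathbb D\mathcal K)$. For the constant object one has
\[
\gr^F_{-p}\DR(\bbQ_X^H)[p]\simeq\DB^p_X\,.
\]
See \cite[\S2]{Sa88} and \cite{Sa00}, or the summary in~\cite{PP}. The complex $\DB^p_X$ has no cohomology in negative degrees. There is a natural map $\Omega^p_X\to\DB^p_X$, which is an isomorphism over the smooth locus.

Let $X_j$ be the irreducible components of $X$. The \emph{intersection Du Bois complexes} are
\[
\IDB^p_X=\gr^F_{-p}\DR(\cI_X)[p]\,,\qquad\text{where}\quad\cI_X=\bigoplus_j\IC^H_{X_j}[-\dim X_j]\,.
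\]
They too agree with $\Omega^p_X$ over the smooth locus.

\begin{lemma}
\label{lem:summand}
Let $X$ be a complex variety.
\begin{enumerate}[\quad\rm(1)]
\item If $f\colon Z\to X$ is proper and surjective with $Z$ smooth, then $\IDB^p_X$ is a direct summand of $\bR f_*\Omega^p_Z$ for each $p$. In particular, it has no cohomology in negative degrees.
\item If $\mu\colon\wt X\to X$ is a resolution of singularities, then the pull-back of one-forms factors as
\[
\Omega^1_X\lra\DB^1_X\lra\IDB^1_X\lra\bR\mu_*\Omega^1_{\wt X}\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For each $j$ choose a connected component $Z_j$ of $Z$ with image $X_j$. By the decomposition theorem~\cite[\S4.5]{Sa90}, the complex $f_*\bbQ^H_{Z_j}$ is a direct sum of shifts of simple Hodge modules. Over a dense open subset of $X_j$, the constant variation is a direct summand of $R^0f_*\bbQ_{Z_j}$. Hence $\IC^H_{X_j}[-\dim X_j]$ is a direct summand of $f_*\bbQ^H_{Z_j}$. Now apply $\gr^F_{-p}\DR$.

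(2) By the proof of (1) there are maps $a\colon\cI_X\to\mu_*\bbQ^H_{\wt X}$ and $b\colon\mu_*\bbQ^H_{\wt X}\to\cI_X$ with $ba=\mathrm{id}$. They are mutually inverse over a dense smooth open subset $U$ over which $\mu$ is an isomorphism. Let $u\colon\bbQ^H_X\to\mu_*\bbQ^H_{\wt X}$ be the natural map. Then $bu$ and $a$ induce the second and third maps in the statement. The composition of all three amounts to a map of sheaves $\Omega^1_X\to\mu_*\Omega^1_{\wt X}$. It agrees with the pull-back over $U$, and hence everywhere, because $\mu_*\Omega^1_{\wt X}$ is torsion-free.
\end{proof}

\subsection{Local complete intersections}
\label{ss:lci}
A local complete intersection variety $X$ has \emph{$m$-Du Bois singularities} if $\Omega^p_X\to\DB^p_X$ is an isomorphism for $p\le m$. Let $\mu\colon\wt X\to X$ be a resolution that is an isomorphism over the smooth locus, such that the reduced preimage $\Delta$ of the singular locus is a simple normal crossing divisor. Then $X$ has \emph{$m$-rational singularities} if $\Omega^p_X\to\bR\mu_*\Omega^p_{\wt X}(\log\Delta)$ is an isomorphism for $p\le m$; see~\cite{MP2}.

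Both conditions are local. So suppose that $X$ is defined by an ideal $I$, generated by a regular sequence $f_1,\dots,f_c$, in a smooth affine variety $Y$ of dimension $n$ with coordinates $x_1,\dots,x_n$. Let $J\subseteq\cO_X$ be the Jacobian ideal. Set
\[
H=\hh^c_I(\cO_Y)\qquad\text{and}\qquad E_j=\{h\in H\mid I^{j+1}h=0\}\,.
\]
Then $E_{-1}=0$, and $E_j/E_{j-1}$ is a free $\cO_X$-module. A basis is given by the classes $[1/f^b]$, where $b=(b_1,\dots,b_c)$ has positive entries with sum $|b|=c+j$.

The $\mathcal D_Y$-module $H$ underlies the mixed Hodge module dual to $\bbQ^H_X[\dim X]$, up to a Tate twist. Its Hodge filtration, indexed as in~\cite{MP}, satisfies $F_jH\subseteq E_j$. Dualizing the surjection $\bbQ^H_X[\dim X]\to\IC^H_X$ gives a submodule $W\subseteq H$, with $F_jW=W\cap F_jH$. Let $N$ be either $H$ or $W$. Each $\partial/\partial x_l$ maps $F_jN$ into $F_{j+1}N$, and $\gr^F_jN$ is a coherent $\cO_X$-module. The following statements hold.

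\begin{enumerate}[\quad\rm(1)]
\item In $D^b_{\mathrm{coh}}(X)$, the complex
\[
\Omega^{n-p}_Y\otimes\gr_0^FN\lra\Omega_Y^{n-p+1}\otimes\gr^F_1N\lra\cdots\lra\Omega^n_Y\otimes\gr^F_pN\,,
\]
placed in degrees $0,\dots,p$, is isomorphic to $\bR\mathcal{H}om_X(\DB^p_X,\omega_X)$ when $N=H$, and to $\bR\mathcal{H}om_X(\IDB^p_X,\omega_X)$ when $N=W$. This is the duality in~\ref{ss:dr}; compare \cite[\S13]{MP}.
\item Under the identification $\omega_Y\otimes E_0=\omega_X$, the submodule $\omega_Y\otimes F_0W$ is $\mu_*\omega_{\wt X}$. This is due to Saito; see~\cite[\S8]{KS}.
\item $X$ has $m$-Du Bois singularities if and only if $F_jH=E_j$ for all $j\le m$ \cite[Theorem~F]{MP}. It has $m$-rational singularities if and only if $F_jW=E_j$ for all $j\le m$ \cite[Theorems 1.1 and 1.2]{CDM}.
\item If $X$ is singular and has $m$-Du Bois singularities, then $2m+1\le\dim X$; see~\cite[\S1]{MP}.
\end{enumerate}

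\begin{lemma}
\label{lem:killed}
In the setting of \ref{ss:lci}, let $j\ge0$ and suppose $F_{j-1}N=E_{j-1}$. Then $E_j/F_jN$ is an $\cO_X$-module annihilated by $J$.
\end{lemma}

\begin{proof}
The module $M=E_j/F_jN$ is a quotient of $E_j/E_{j-1}$, so it is an $\cO_X$-module.

Suppose $j=0$. The image of the natural map $\Omega_X^{n-c}\to\omega_X$ is $J\omega_X$. K\"ahler differentials pull back to regular forms on $\wt X$, so $J\omega_X\subseteq\mu_*\omega_{\wt X}$. By \ref{ss:lci}(2) this gives $JE_0\subseteq F_0W\subseteq F_0N$.

Suppose $j\ge1$. Let $a$ be a vector of positive integers with $|a|=c+j-1$, and let $\epsilon_1,\dots,\epsilon_c$ be the standard basis vectors. The class $[1/f^a]$ lies in $E_{j-1}=F_{j-1}N$, so its partial derivatives lie in $F_jN$. Hence in $M$ one has
\[
\sum_{i=1}^c\frac{\partial f_i}{\partial x_l}\,a_i\,[1/f^{a+\epsilon_i}]=0\qquad\text{for $l=1,\dots,n$.}
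\]
The $a_i$ are invertible, so by Cramer's rule each $c\times c$ minor of the Jacobian matrix annihilates the image of each $[1/f^{a+\epsilon_i}]$ in $M$. Since $j\ge1$, every basis element of $E_j/E_{j-1}$ has this form for some $a$ and $i$. Thus $JM=0$.
\end{proof}

\section{Applications}
We now combine the preceding results to obtain the theorems announced in the Introduction.

\begin{theorem}
\label{thm:main}
Let $X$ be a complex variety and $m\ge1$ an integer.
\begin{enumerate}[\quad\rm(1)]
\item The complexes $\DB^0_X,\dots,\DB^m_X$ are perfect if and only if $X$ is a local complete intersection with $m$-Du Bois singularities.
\item The complexes $\IDB^0_X,\dots,\IDB^m_X$ are perfect if and only if $X$ is a local complete intersection with $m$-rational singularities.
\end{enumerate}
\end{theorem}

\begin{proof}
We treat the two parts together. Write $C^p$ for $\DB^p_X$ in case (1) and for $\IDB^p_X$ in case (2).

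We first show that if $C^1$ is perfect, then $X$ is a local complete intersection. Fix a closed point $x$ and set $R=\cO_{X,x}$. Let $\mu\colon\wt X\to X$ be a resolution. The map $\wt X\times_X\Spec\widehat R\to\Spec\widehat R$ is proper and surjective. So for each minimal prime $\mathfrak q$ of $\widehat R$ there is a point over $\mathfrak q$, and it specializes to a closed point $y$ of $\mu^{-1}(x)$. The kernel of $\widehat R\to\widehat\cO_{\wt X,y}$ is then contained in $\mathfrak q$. Let $T$ be the product of these power series rings, one for each $\mathfrak q$. As $\widehat R$ is reduced, $\widehat R\to T$ is injective.

Let $P$ be the stalk of $C^1$ at $x$. It is perfect and has no cohomology in negative degrees. Lemma~\ref{lem:summand}(2), followed by restriction to the completed local rings, gives morphisms
\[
\Omega^1_{X,x}\lra P\lra(\bR\mu_*\Omega^1_{\wt X})_x\lra\Omega_T
\]
whose composition is the pull-back of forms. The first morphism corresponds to a derivation $R\to\hh^0(P)$. Theorem~\ref{thm:ci} applies and shows that $R$ is a complete intersection.

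In proving either implication we may now assume that $X$ is as in~\ref{ss:lci}. Set $N=H$ in case (1) and $N=W$ in case (2). By \ref{ss:lci}(3), it remains to prove that $C^0,\dots,C^m$ are perfect if and only if $F_jN=E_j$ for all $j\le m$. As $\omega_X$ is invertible, $C^p$ is perfect if and only if the complex in \ref{ss:lci}(1) is.

If $F_jN=E_j$ for $j\le m$, then for $p\le m$ that complex consists of free modules. So $C^p$ is perfect.

Conversely, assume that $C^0,\dots,C^m$ are perfect. Let $0\le j\le m$, and suppose by induction that $F_iN=E_i$ for $i<j$. For $p=j$, the complex in \ref{ss:lci}(1) is perfect and all its terms but the last are free. Hence $\gr^F_jN$ is perfect. The exact sequence
\[
0\lra\gr^F_jN\lra E_j/E_{j-1}\lra E_j/F_jN\lra0
\]
shows that $E_j/F_jN$ is perfect. It is annihilated by $J$, by Lemma~\ref{lem:killed}, and so it is zero, by Corollary~\ref{cor:jacobian}. This completes the induction.
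\end{proof}

\subsection{Regularity}
The statements of Kunz type follow by taking $m$ large.

\begin{corollary}
\label{cor:smooth}
For a complex variety $X$ of dimension $d$ the following are equivalent:
\begin{enumerate}[\quad\rm(1)]
\item $X$ is smooth;
\item $\DB^p_X$ is perfect for each $p\le\lceil d/2\rceil$;
\item $\IDB^p_X$ is perfect for each $p\le\lceil d/2\rceil$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (1) implies (2) and (3). For the converses we may assume $d\ge1$. Set $m=\lceil d/2\rceil$. Under either hypothesis, Theorem~\ref{thm:main} shows that $X$ is a local complete intersection that is $m$-Du Bois or $m$-rational. The second property implies the first, by \ref{ss:lci}(3) and the inclusions $F_jW\subseteq F_jH\subseteq E_j$. Since $2m+1>d$, it follows from \ref{ss:lci}(4) that $X$ is smooth.
\end{proof}

\begin{theorem}
\label{thm:kunz}
Let $X$ be a separated scheme of finite type over a field of characteristic zero, and let $f\colon Z\to X$ be a proper surjective map with $Z$ smooth. Then $X$ is smooth if and only if $\bR f_*\Omega^p_Z$ is perfect for each $p\le\lceil(\dim X)/2\rceil$.
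\end{theorem}

\begin{proof}
On a smooth variety every bounded complex with coherent cohomology is perfect, which gives one implication.

For the other, note that $f$ is defined over a finitely generated field, and that such a field embeds in $\bbC$. The complexes $\bR f_*\Omega^p_Z$ commute with extension of the ground field, and such an extension preserves and reflects both perfectness and smoothness. We may thus assume that the ground field is $\bbC$.

Next we check that $X$ is reduced. The map $f$ factors through $X_{\mathrm{red}}$. Let $X_j$ be an irreducible component of $X_{\mathrm{red}}$, with generic point $\eta$, and let $C$ be the direct image of $\IDB^0_{X_j}$ on $X$. By Lemma~\ref{lem:summand}(1), it is a direct summand of $\bR f_*\cO_Z$, and so it is perfect. The stalk $C_\eta$ is the residue field of $\cO_{X,\eta}$, so this artinian ring is a field. The Euler characteristic of $C$ is locally constant and equals $1$ at $\eta$, hence at every $x\in X_j$. A nilpotent element $r\in\cO_{X,x}$ acts as zero on $C_x$. Taking the trace of this endomorphism gives $r=0$.

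Thus $X$ is a complex variety. By Lemma~\ref{lem:summand}(1), the complex $\IDB^p_X$ is perfect for each $p\le\lceil(\dim X)/2\rceil$, and Corollary~\ref{cor:smooth} shows that $X$ is smooth.
\end{proof}

\begin{example}
\label{ex:quadric}
Let $X$ be the quadric cone $x_0^2+\cdots+x_d^2=0$ in $\mathbb A^{d+1}$, with $d\ge1$. Its minimal exponent is $(d+1)/2$, so it has $m$-Du Bois singularities for $m=\lceil d/2\rceil-1$, by~\cite{MOPW}. By \ref{ss:lci}(1) and (3), the complex $\DB^p_X$ is perfect for every $p<\lceil d/2\rceil$. As $X$ is singular, the range in Corollary~\ref{cor:smooth}(2) cannot be shortened.
\end{example}

\begin{remark}
\label{rem:test}
A bounded complex with coherent cohomology that is perfect at a point is perfect in a neighborhood of it. So Corollary~\ref{cor:smooth} also holds locally: $R=\cO_{X,x}$ is regular if and only if all the stalks $\DB^p_{X,x}$ are perfect.

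Suppose that $R$ is a hypersurface, and let $M$ be a finitely generated $R$-module with $\Tor^R_i(M,\DB^p_{X,x})=0$ for all $p$ and all $i\gg0$. Then $M$ has finite projective dimension. Indeed, we may assume that $R$ is singular, so that some $\DB^p_{X,x}$ is not perfect. A high syzygy $L$ of this complex has infinite projective dimension, and $\Tor^R_i(M,L)=0$ for $i\gg0$. Over a hypersurface this forces $M$ to have finite projective dimension, by a theorem of Huneke and Wiegand~\cite[Theorem~1.9]{HW}.
\end{remark}

We do not know whether the last assertion holds without the assumption that $R$ is a hypersurface.

\end{document}
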